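\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\mathrm{div}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1} (#2).}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}

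\title[Pathwise solutions and stochastic flows]{Pathwise solutions and stochastic flows for fractional degenerate conservation laws with nonlinear noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether a scalar conservation law with nonlinear multiplicative noise can be solved path by path, for all initial data at once. The space dimension is arbitrary, and a degenerate fractional diffusion of order less than one may be present. We prove a comparison principle between solutions driven by different noise paths. It yields, for every path, maximal and minimal solutions which form flows, are semicontinuous in the path, and coincide for generic data. For Brownian noise they agree with the stochastic entropy solution, so the equation generates an order-preserving, semicontinuous random dynamical system. We then show that a continuous stochastic flow does not exist in general. For first-order equations in dimension three or higher, with an analytic non-degenerate flux and analytic noise coefficients vanishing at zero, it exists if and only if the noise is linear. In dimension one, for a convex flux behaving like $|u|^q$ and such a nonlinear noise, it exists if $q<3$ and does not exist if $q>3$.
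\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Cauchy problem
\begin{equation}\label{eq:main}
\begin{cases}
du+\big[\LL[A(u)]+\Div f(u)\big]\,dt=\sum_{k\ge1}g_k(u)\,d\beta_k(t), & \text{in }(0,\infty)\times\R^d,\\
u(0,\cdot)=u_0, & \text{in }\R^d.
\end{cases}
\end{equation}
The $\beta_k$ are independent Brownian motions, and $\LL=(-\Delta)^\lambda$ is given by
\[
\LL[\varphi](x)=c_\lambda\,\mathrm{P.V.}\int_{\R^d}\frac{\varphi(x)-\varphi(x+h)}{|h|^{d+2\lambda}}\,dh .
\]
The function $A$ is non-decreasing and may be constant on intervals. For $A=0$, \eqref{eq:main} is the usual stochastic conservation law.

Bhauryal, Koley and Vallet \cite{BKV} proved that \eqref{eq:main} has a unique entropy solution for each $u_0\in L^2(\R^d)$, and that
\begin{equation}\label{eq:mean}
\E\|u(t)-\tilde u(t)\|_{L^1}\le\|u_0-\tilde u_0\|_{L^1}.
\end{equation}
Here the solution is defined outside a null set which depends on $u_0$, and stability holds only in the mean. This leaves a basic question. Can one fix a realization of the noise, solve the equation for all data simultaneously, and obtain a flow? Such a flow is the starting point of the theory of random dynamical systems. A pathwise theory is also what one needs when the noise is not a semimartingale.

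We answer the question for $\lambda<1/2$, the range in which even a non-degenerate diffusion does not prevent shocks. There is always an order-preserving, semicontinuous flow. But in general there is no continuous one: almost surely there are exceptional data, depending on the path, from which the pathwise solution is not unique.

\subsection{Entropy and Pathwise Formulations}

Write $\LL=\LL_r+\LL^r$, where $\LL_r$ and $\LL^r$ are the integrals over $\{|h|\le r\}$ and $\{|h|>r\}$.

\begin{defi}[Stochastic entropy solution, \cite{BKV}]\label{def:entropy}
A predictable process $u$, belonging to $L^\infty(0,T;L^2(\Omega\times\R^d))$ for all $T$, is a stochastic entropy solution of \eqref{eq:main} if
\begin{align*}
0\le{}&\int\eta(u_0)\varphi(0)\,dx+\iint\Big(\eta(u)\partial_t\varphi+\zeta(u)\cdot\nabla\varphi-\eta'(u)\LL^r[A(u)]\varphi-A^\eta(u)\LL_r[\varphi]\Big)dx\,dt\\
&+\frac12\sum_k\iint\eta''(u)g_k(u)^2\varphi\,dx\,dt+\sum_k\iint\eta'(u)g_k(u)\varphi\,dx\,d\beta_k\qquad\text{a.s.}
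\end{align*}
for all $r>0$, all $0\le\varphi\in C_c^\infty([0,\infty)\times\R^d)$ and all convex $\eta\in C^2(\R)$. Here $\zeta'=\eta'f'$ and $(A^\eta)'=\eta'A'$.
\end{defi}

In the pathwise formulation the noise enters only through the flow of the scalar equation
\begin{equation}\label{eq:sde}
dZ_t(\xi)=\sum_kg_k(Z_t(\xi))\,d\beta_k(t),\qquad Z_0(\xi)=\xi .
\end{equation}

\begin{defi}[Signal]
Let $\cD$ be the set of increasing $C^2$ diffeomorphisms of $\R$, with the $C^2_{\rm loc}$ topology. A \emph{signal} is a c\`adl\`ag path $Z:[0,\infty)\to\cD$. Signals carry the topology given by the seminorms $\sup_{t\le T}\|Z_t\|_{C^2([-M,M])}$. A \emph{step signal} is a piecewise constant signal with locally finitely many jumps.
\end{defi}

Step signals are dense. Let $S(t)$ be the entropy solution semigroup on $L^\infty(\R^d)$ of \eqref{eq:main} without noise. For a step signal $Z$, we define $V_{s,t}[Z]$ by
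\[
V_{s,t}[Z]v=z^{-1}\big(S(t-s)z(v)\big)\qquad\text{if }Z\equiv z\text{ on }[s,t),
\]
and by composition for general $s\le t$. Thus $u=Z_t(v)$ solves the deterministic equation between the jumps of $Z$, and is mapped pointwise by $Z_t\circ Z_{t-}^{-1}$ at a jump.

Let $\cB$ be the set of bounded Borel functions on $\R^d$ which have a limit at infinity. Let $\cC$ and $\cU$ be the subsets of continuous and of upper semicontinuous functions. We write $v\prec p$ if $\sup(v-p)<0$.

\begin{defi}[Maximal and minimal solutions]\label{def:max}
Let $Z$ be a signal and $v\in\cB$. Denote by $\cM_{s,t}(v)$ the set of $p\in\cC$ for which there is $q\in\cC$, $q\succ v$, such that
\[
V_{s,t}[Z']q\le p\quad\text{a.e., for all step signals $Z'$ in some neighbourhood of $Z$.}
\]
Set $V^+_{s,t}[Z]v=\inf\cM_{s,t}(v)$, pointwise. Define $V^-_{s,t}[Z]v$ as a supremum, with all inequalities reversed. If $Z_0=\id$, we call
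\[
U_t^\pm[Z]u_0=Z_t\big(V_{0,t}^\pm[Z]u_0\big)
\]
the \emph{maximal} and \emph{minimal solutions}. The datum $u_0$ is \emph{determinate} if they coincide a.e. in $(0,\infty)\times\R^d$.
\end{defi}

\subsection{Earlier works and outline of this paper}

The deterministic theory is due to Kru\v{z}kov \cite{Kr} for $A=0$, and to Alibaud \cite{Al}, Cifani and Jakobsen \cite{CJ}, and Endal and Jakobsen \cite{EJ} in the nonlocal case. For nonlinear multiplicative noise, well-posedness in the mean was established by Feng and Nualart \cite{FN}, Debussche and Vovelle \cite{DV}, and Bauzet, Vallet and Wittbold \cite{BVW}. Fractional equations are treated in \cite{BKV,Ch}. The approximation by step signals is the splitting method of Holden and Risebro \cite{HR}. Its convergence in the mean, for $A=0$, was proved by Karlsen and Storr{\o}sten \cite{KS}.

The existence of flows is a classical difficulty for stochastic partial differential equations, because Kolmogorov's continuity theorem is not available on an infinite-dimensional space of data; see Flandoli \cite{Fl}. For conservation laws, flows are known when the $L^1$ contraction holds path by path, up to a factor. This covers additive noise, as in E, Khanin, Mazel and Sinai \cite{EKMS}, rough fluxes, as in Lions, Perthame and Souganidis \cite{LPS}, and affine noise, as in Friz and Gess \cite{FG}. For porous medium equations with linear multiplicative noise see Fehrman and Gess \cite{FeG}. Hofmanov\'a \cite{Ho} combines a rough flux with a nonlinear source, the latter being treated by It\^o calculus.

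In the theory of viscosity solutions, a nonlinear source is removed by the substitution $u=Z_t(v)$; see Lions and Souganidis \cite{LS}. As pointed out in \cite{LPS}, the corresponding reduction fails for conservation laws, because a nonlinear change of unknown alters the speed of shocks. To our knowledge, for equations with shocks and non-affine noise, a flow had been neither constructed nor ruled out.

Our proofs rest on two new ingredients.
\begin{itemize}
\item[(a)] We propagate the \emph{distance between the graphs} of two ordered solutions, instead of their $L^1$ distance. A change of unknown close to the identity changes every shock speed only slightly, and a slow loss of distance pays for this error. The cost does not depend on the number of jumps of the signal. The fractional term is absorbed by a vertical gap with a H\"older profile of exponent $1-2\lambda$.
\item[(b)] When the noise is nonlinear, the distance between two nearby shocks changes each time they cross a small bump. The change depends on the increment of the noise between entry and exit. Bumps placed according to the future of the path separate the shocks in a time which does not depend on their initial distance.
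\end{itemize}
Several ideas come from the deterministic theory. Extremal solutions and generic uniqueness are modelled on the level set approach to front propagation \cite{ES,BSS}. Giga \cite{Gi} proved comparison principles of this geometric kind for equations with shocks, and suprema of entropy subsolutions are used by Silvestre \cite{Si}. Our one-dimensional Lipschitz estimate counts the waves crossed by the difference of two solutions, in the spirit of Liu and Yang \cite{LY}.

Section~\ref{sec:tech} contains the assumptions and the results. The pathwise theory is built in Section~\ref{sec:path} and applied to Brownian noise in Section~\ref{sec:rds}. Sections~\ref{sec:lip} and~\ref{sec:noflow} deal with the existence and the non-existence of continuous flows. Space-dependent noise is considered in Section~\ref{sec:ext}. Appendix~\ref{app} justifies an auxiliary deterministic scheme.

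\section{Technical Framework and Statement of the Main Results}\label{sec:tech}

Constants $c,C>0$ may vary from one occurrence to the next. Divided differences are written
\[
f[a,b]=\int_0^1f'(a+\theta(b-a))\,d\theta .
\]
We use the following assumptions.
\begin{itemize}
\item[(A.1)] $f\in C^1(\R;\R^d)$ is Lipschitz continuous and $f(0)=0$.
\item[(A.2)] $A$ is non-decreasing and Lipschitz continuous, $A(0)=0$, and $0<\lambda<1/2$.
\item[(A.3)] $g_k\in C^4(\R)$, $g_k(0)=0$, and $\sum_k\sum_{j=1}^4\|g_k^{(j)}\|_\infty^2<\infty$.
\end{itemize}
Assumptions (A.1) and (A.2) are in force throughout, and (A.3) whenever the noise is Brownian. We rely on three groups of known facts.

First, $S(t)$ preserves the order, fixes constants and commutes with translations \cite{Kr,CJ,EJ}. It is a contraction for the $L^1$ distance, and it is continuous in time with values in $L^1_{\rm loc}$. The weight $\w(x)=(1+|x|^2)^{-d/2-\lambda}$ satisfies
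\begin{equation}\label{eq:weight}
|\nabla\w(x)|+\int\frac{|\w(x)-\w(x+h)|}{|h|^{d+2\lambda}}\,dh\le C\w(x).
\end{equation}
Hence Kato's inequality gives, with $\|u\|_\w=\int|u|\w\,dx$,
\begin{equation}\label{eq:wcontr}
\|S(t)u-S(t)\tilde u\|_\w\le e^{C_*t}\|u-\tilde u\|_\w .
\end{equation}
We write $H(t)$ for $S(t)$ when $A=0$. This semigroup has finite speed of propagation.

Second, we work on the canonical two-sided Wiener space, with shifts $\vartheta_s$. On an invariant set of full measure, \eqref{eq:sde} defines a continuous signal $Z(\omega)$ such that $Z_{t+s}(\omega)=Z_t(\vartheta_s\omega)\circ Z_s(\omega)$ for all $s,t\ge0$ \cite{Ku,AS}. By the moment bounds in \cite{Ku} and Kolmogorov's theorem, $t\mapsto Z_t\in C^2([-M,M])$ is locally $\alpha$-H\"older for all $\alpha<1/2$ and all $M$.

Third, for $u_0\in L^2(\R^d)$ the stochastic entropy solution exists, is unique, and satisfies \eqref{eq:mean} \cite{BKV}.

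Our first result is deterministic and requires no time regularity of the signal beyond its definition.

\begin{thm}[Pathwise Theory]\label{thm:path}
Let $Z$ be a signal and $v\in\cB$. The following statements hold, together with their counterparts for $V^-$.
\begin{itemize}
\item[(i)] \emph{Flow.} $V^+_{s,t}$ is an order-preserving map from $\cB$ to $\cU$. It is the identity on $\cU$ when $s=t$, and $V^+_{t,t'}V^+_{s,t}=V^+_{s,t'}$ for all $s\le t\le t'$.
\item[(ii)] \emph{Comparison.} $V^-_{s,t}v\le V^+_{s,t}v$. If $v\prec q\prec\tilde v$ with $q\in\cC$ and $\tilde v\in\cB$, then $V^+_{s,t}v\le V^-_{s,t}\tilde v$. If $Z$ is a step signal, then $V_{s,t}v$ lies a.e. between $V^-_{s,t}v$ and $V^+_{s,t}v$.
\item[(iii)] \emph{Stability.} If $V^+_{0,t}[Z]v\prec p\in\cC$, there is $q\in\cC$, $q\succ v$, such that $V^+_{0,\tilde t}[\tilde Z]\tilde v\prec p$ for all $\tilde v\prec q$ and all $(\tilde t,\tilde Z)$ near $(t,Z)$. In particular, if $Z^n\to Z$, $t_n\to t$ and $v^n\to v$ uniformly, then pointwise
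\begin{equation}\label{eq:sandwich}
V^-_{0,t}[Z]v\le\liminf_nV^-_{0,t_n}[Z^n]v^n\le\limsup_nV^+_{0,t_n}[Z^n]v^n\le V^+_{0,t}[Z]v .
\end{equation}
\item[(iv)] \emph{Generic uniqueness.} Let $Z_0=\id$. For $u_0\in\cC$, the datum $u_0+\theta$ is determinate for all but countably many $\theta\in\R$. The determinate data form a dense $G_\delta$ subset of $(\cC,\|\cdot\|_\infty)$.
\end{itemize}
\end{thm}

\begin{rem}
Suppose that there are finitely many $g_k$, all in $C_b^\infty$. Then every geometric rough path defines a signal, which depends continuously on the rough path \cite[Chapter 11]{FV}. So Theorem~\ref{thm:path} applies, for instance, to fractional Brownian motion with Hurst index greater than $1/4$. By \eqref{eq:sandwich}, at a determinate datum the solution is continuous in the rough path and in the datum, with values in $L^1_{\rm loc}([0,\infty)\times\R^d)$.
\end{rem}

\begin{thm}[Random Dynamical System]\label{thm:rds}
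Let $Z$ be the flow of \eqref{eq:sde}.
\begin{itemize}
\item[(i)] The maps $\Psi(t,\omega)=U_t^+[Z(\omega)]$ form an order-preserving random dynamical system on $\cU$. That is, $\Psi(0,\omega)=\id$,
\[
\Psi(t+s,\omega)=\Psi(t,\vartheta_s\omega)\circ\Psi(s,\omega)\qquad\text{for all }s,t\ge0
\]
on an invariant set of full measure, and $\Psi$ is jointly measurable. Here $\cU$ carries the $\sigma$-algebra generated by the sets $\{u\prec p\}$, $p\in\cC$.
\item[(ii)] Let $u_0\in\cB$ be deterministic and continuous almost everywhere. Then, almost surely, $U_t^+u_0=U_t^-u_0$ a.e. in $\R^d$ for all $t\ge0$. If also $u_0\in L^2(\R^d)$, this process is the stochastic entropy solution of \eqref{eq:main}.
\end{itemize}
\end{thm}

It remains to decide whether the null set in (ii) can be chosen independently of $u_0$. A \emph{modification} of the solution map is a family of maps $\tilde U_t(\omega)$ such that, for each $t$ and each $u_0$, $\tilde U_tu_0$ is almost surely the stochastic entropy solution at time $t$. We say that \eqref{eq:main} has a \emph{continuous flow} if it has a modification which is a cocycle on $L^1\cap L^\infty$ and whose maps are $L^1$-continuous on $L^\infty$-bounded sets.

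\begin{thm}[Lipschitz Flow in One Dimension]\label{thm:lip}
Let $d=1$ and $A=0$. Assume that, for some $m\ge1$ and every $R$,
\begin{equation}\label{eq:convex}
f'(b)-f'(a)\ge c_R(b-a)^m\qquad\text{for }-R\le a\le b\le R .
\end{equation}
Let $Z$ be a signal with $Z_0=\id$ which is locally $\alpha$-H\"older in time with values in $C^2_{\rm loc}$, where $\alpha+1/m>1$. Then $U^+_tu_0=U^-_tu_0$ a.e., for all $t$ and all a.e. continuous $u_0\in\cB$. For such data, bounded by $M$, and for $t\le T$,
\[
\|U^+_tu_0-U^+_t\tilde u_0\|_{L^1}\le C(f,Z,M,T)\,\|u_0-\tilde u_0\|_{L^1}.
\]
In particular, \eqref{eq:main} has a continuous flow if $m<2$.
\end{thm}

\begin{thm}[Non-Existence of a Continuous Flow]\label{thm:noflow}
Let $d\ge1$ and let $A$ vanish on $[-\bar u,\bar u]$. Assume that, for some unit vector $e$, the function $F(u)=e\cdot(f(u)-f'(0)u)$ is $C^2$ on $[0,\bar u]$ and satisfies
\begin{equation}\label{eq:flat}
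0<F''(u)\le Cu^{m-1}\quad\text{on }(0,\bar u],\qquad\text{with }m>2 .
\end{equation}
Assume also that $g_k(\xi)\ne g_k'(0)\xi$ for some $k$ and some $\xi\in(0,\bar u)$. Then there are $R>0$ and a stopping time $T_*>0$ with the following properties.
\begin{itemize}
\item[(i)] Almost surely, for every $t\in(0,T_*)$ there is a continuous $u_0$, vanishing outside $B_R$, such that $U_t^-u_0<U_t^+u_0$ on a set of positive measure.
\item[(ii)] Any modification $\tilde U_t$ is almost surely discontinuous at all rational times $t\in(0,T_*)$, even as a map from $(C_0(B_R),\|\cdot\|_\infty)$ to the space of distributions.
\end{itemize}
\end{thm}

In high dimension, \eqref{eq:flat} is not a special property of the flux.

\begin{cor}[Classification]\label{cor}
Let all the $g_k$ be real analytic.
\begin{itemize}
\item[(i)] Let $d\ge3$ and let $A$ vanish near $0$. Assume that $f$ is analytic near $0$ and that no $e\cdot f$, $e\ne0$, is affine there. Then \eqref{eq:main} has a continuous flow if and only if all the $g_k$ are linear.
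\item[(ii)] Let $d=1$ and $A=0$. Let $f(u)=|u|^q$ near $0$, and let $f$ be $C^2$ with $f''>0$ away from $0$. Assume that some $g_k$ is not linear. Then \eqref{eq:main} has a continuous flow if $1<q<3$, and has none if $q>3$.
\end{itemize}
\end{cor}

Part (i) applies to every flux which agrees near $0$ with the Burgers flux $(u^2/2,\dots,u^{d+1}/(d+1))$. It shows that the restriction to affine noise in \cite{FG} cannot be removed. We do not treat $\lambda\ge1/2$. The existence of a continuous flow also remains open in the borderline cases $q=3$ and of the Burgers flux with $d=2$.

\section{Proof of Theorem \ref{thm:path}: Pathwise Theory}\label{sec:path}

\subsection{Change of unknown across shocks}

\begin{lem}\label{lem:shock}
Let $u_i(t)=H(t)u_i(0)$, $i=1,2$, be bounded, and let $\kappa,r>0$. Let $\Theta$ be $C^1$, with $\Theta'>0$, on a compact interval containing the range of $u_1$, and assume that on this interval
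\begin{equation}\label{eq:speeds}
\big|f[\Theta(a),\Theta(b)]-f[a,b]\big|\le\kappa .
\end{equation}
If $\Theta(u_1(0,\cdot+y))\le u_2(0)$ a.e. for all $|y|<r$, then
\[
\Theta(u_1(t,\cdot+y))\le u_2(t)\quad\text{a.e., for all }|y|<r-\kappa t .
\]
If the hypothesis holds only in $B(x_0,R)$, the conclusion holds in $B(x_0,R-\|f'\|_\infty t)$.
\end{lem}

\begin{proof}
A bounded function $W$ is a subsolution for the flux $f$ if
\[
\partial_t(W-k)^++\Div\big(f[W,k](W-k)^+\big)\le0\qquad\text{for all }k\in\R .
\]
The maximum of two subsolutions is a subsolution. Indeed, $W_1(t,x)\vee W_2(s,y)\vee k$ satisfies the conservation law with the sign $\le$ in each set of variables; one adds the two inequalities and lets $(s,y)\to(t,x)$ as in \cite{Kr}. By monotone convergence the same is true of bounded countable suprema.

\step{1}{A supremum over shrinking balls} For $t<r/\kappa$ let
\[
W(t,x)=\esssup_{|y|<r-\kappa t}u_1(t,x+y).
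\]
Since translations are continuous in $L^1_{\rm loc}$, this is a.e. the supremum over any countable dense set of such $y$.

Fix a vector $b$ with $|b|\le\kappa$. For $y\in\mathbb Q^d$, set $W_y(t,x)=u_1(t,x+y-tb)$ if $|y-tb|<r-\kappa t$, and $W_y=\operatorname{ess\,inf}u_1$ otherwise. The function $t\mapsto|y-tb|+\kappa t$ is non-decreasing. So $W_y$ is an entropy solution for the flux $f(u)+bu$ up to some time, at which it drops to a constant lying below it. Hence $W_y$ is a subsolution for that flux, and so is $\sup_yW_y=W$. This holds for every $|b|\le\kappa$.

\step{2}{Pointwise form of the inequalities} The distributions $\partial_tW+\Div f(W)+b\cdot\nabla W$ are nonpositive, hence Radon measures. Taking differences in $b$ shows that $\nabla W$ is a measure. Then so are $\Div f(W)$ and $\partial_tW$. Thus $W\in BV_{\rm loc}((0,r/\kappa)\times\R^d)$.

Write $DW=(n_t,n_x)|DW|$, and let $W^-\le W^+$ be the approximate lower and upper limits of $W$. By the chain rule in $BV$ \cite[Section 3.10]{AFP}, a $BV_{\rm loc}$ function is a subsolution for $f$ if and only if
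\begin{equation}\label{eq:RH}
n_t+f[W^+,k]\cdot n_x\le0\quad\text{for all }k\in[W^-,W^+],\qquad|DW|\text{-a.e.}
\end{equation}
Apply this to the fluxes $f(u)+bu$, for a countable dense set of $b$. We obtain \eqref{eq:RH} with the extra term $\kappa|n_x|$ on the left. The function $\Theta(W)$ has the same polar vector $(n_t,n_x)$, and its approximate limits are $\Theta(W^\pm)$. By \eqref{eq:speeds} it satisfies \eqref{eq:RH}. So $\Theta(W)$ is a subsolution for $f$.

\step{3}{Conclusion} By comparison, $W(t)\le H(t)W(0)$, and the right-hand side tends to $W(0)$ in $L^1_{\rm loc}$ as $t\to0$. Moreover $\Theta(W(0))\le u_2(0)$ wherever the hypothesis holds. Kru\v{z}kov's local comparison principle gives $\Theta(W)\le u_2$ a.e. in the corresponding cone. Continuity of $u_1$ and $u_2$ in time gives the conclusion for every $t$.
\end{proof}

\subsection{Comparison between different signals}

For $v_1,v_2\in L^\infty(\R^d)$ we write
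\[
v_1\ll_rv_2\qquad\text{if}\qquad v_1(\cdot+y)+r\le v_2\ \text{ a.e., for all }|y|<r .
\]
Fix $M,\Lambda,T\ge1$ and put $I=[-M-1,M+1]$. A step signal is \emph{admissible} if $\|Z_t\|_{C^2(I)}\le\Lambda$ and $\inf_I\partial_\xi Z_t\ge1/\Lambda$ for $t\le T$. Given any signal, and given $M$ and $T$, all step signals near it are admissible for a common $\Lambda$. Note that $V_{s,t}$ preserves the bound $|v|\le M$.

\begin{prop}\label{prop:comp}
For every $r\in(0,1]$ there are $\eps,r'>0$ with the following property. Let $Z^1,Z^2$ be admissible, with $\|Z^1_t-Z^2_t\|_{C^1(I)}\le\eps$ for $t\le T$. If $|v_1|,|v_2|\le M$ and $v_1\ll_rv_2$, then
\[
V_{s,t}[Z^1]v_1\ll_{r'}V_{s,t}[Z^2]v_2\qquad\text{for }s\le t\le T .
\]
\end{prop}

The point is that $\eps$ and $r'$ do not depend on the number of jumps. In the proof we separate convection from diffusion. Let $E_\tau u=u-\tau\LL^\tau[A(u)]$. For small $\tau$ this map preserves the order and fixes constants, and
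\begin{equation}\label{eq:trotter}
\big(E_{t/N}H(t/N)\big)^Nu\longrightarrow S(t)u\quad\text{in }L^1_{\rm loc},\qquad u\in L^\infty(\R^d);
\end{equation}
see Appendix~\ref{app}.

\begin{proof}
Let $\gamma=1-2\lambda\in(0,1)$ and $\kappa=r/(4T)$. We propagate the property
\[
\mathbf P(\rho,\sigma):\qquad v_1(\cdot+y)+\sigma(\rho-|y|)^\gamma\le v_2\quad\text{a.e., for all }|y|<\rho .
\]
Choose $\sigma_0\in(0,r]$ so small that $|f'(a)-f'(b)|\le\kappa$ for all $a,b\in[-\Lambda,\Lambda]$ with $|a-b|\le2\Lambda\sigma_0$. Then $\mathbf P(r,\sigma_0)$ holds initially. We require $\eps\le\sigma_0$.

Consider a time interval on which $Z^i\equiv z_i$. We examine one step of \eqref{eq:trotter} applied to $u_i=z_i(v_i)$, assuming $\mathbf P(\rho,\sigma)$ with $\rho\le r$ and $\sigma\le\sigma_0$.

\step{1}{Convection} Let $0<D<\rho$ and $\nu=\sigma D^\gamma$. The map $\Theta=z_2(z_1^{-1}(\cdot)+\nu)$ satisfies $|\Theta-\id|\le\Lambda\nu+\eps$ on $z_1([-M,M])$, so \eqref{eq:speeds} holds. By Lemma~\ref{lem:shock}, the inequality $v_1(\cdot+y)+\nu\le v_2$, valid for $|y|<\rho-D$, remains valid after applying $H(\tau)$ for $|y|<\rho-D-\kappa\tau$. Since $D$ is arbitrary, $H(\tau)$ turns $\mathbf P(\rho,\sigma)$ into $\mathbf P(\rho-\kappa\tau,\sigma)$.

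\step{2}{Diffusion} Fix $y$ with $D=\rho-|y|>0$. Put $\nu=\sigma D^\gamma$, and let $B$ be any ball of radius $D/4$. For a.e. $x,x'\in B$, property $\mathbf P(\rho,\sigma)$ gives
\[
v_2(x)-v_1(x'+y)\ge\sigma(D-|x-x'|)^\gamma\ge\nu-\frac\nu D|x-x'| .
\]
Define
\[
p_1(x)=\esssup_{x'\in B}\Big(v_1(x'+y)-\frac\nu D|x-x'|\Big)\ \text{ in }B,\qquad p_1=v_1(\cdot+y)\ \text{ outside }B,
\]
and $p_2=p_1+\nu$. Then $v_1(\cdot+y)\le p_1$ and $p_2\le v_2$ a.e., and the $p_i$ are $\nu/D$-Lipschitz in $B$. Since $E_\tau$ preserves the order, it suffices to follow $p_1$ and $p_2$.

Let $\ell_i=\LL^\tau[A(z_i(p_i))]$, and consider a point of the concentric ball of radius $D/8$. The region $|h|\le D/8$ contributes at most $C(\nu/D)D^{1-2\lambda}$ to $|\ell_i|$, because $\lambda<1/2$. In the region $|h|>D/8$ we use $|A(z_1(p_1))-A(z_2(p_2))|\le C(\nu+\eps)$. We get
\[
|\ell_i|\le C\min(D^{-2\lambda},\tau^{-2\lambda}),\qquad|\ell_1-\ell_2|\le C(\nu+\eps)D^{-2\lambda}.
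\]
The increments $\Delta_i=z_i^{-1}(E_\tau z_i(p_i))-p_i$ satisfy $\Delta_i=-\tau\ell_i/z_i[p_i,p_i+\Delta_i]$. Therefore
\[
|\Delta_1-\Delta_2|\le C\tau|\ell_1-\ell_2|+C\tau|\ell_1|\big(\eps+\nu+|\Delta_1-\Delta_2|\big).
\]
For small $\tau$ the last term is absorbed, since $\tau|\ell_1|\le C\tau^\gamma$. As $B$ is arbitrary, after applying $E_\tau$ we have
\begin{equation}\label{eq:gap}
v_2-v_1(\cdot+y)\ge\sigma D^\gamma-C_0\tau(\sigma D^\gamma+\eps)D^{\gamma-1}\quad\text{a.e.},
\end{equation}
where $C_0$ depends only on $d,\lambda,A,M,\Lambda$.

\step{3}{Choice of the constants} Choose $K$ such that $C_0D^\gamma\le KD+\gamma\kappa/4$ for all $D\in(0,1]$. Then choose $\eps\le\sigma_0$ with $C_0\eps\le\gamma\kappa\sigma_0e^{-2KT}/4$. Suppose that $\sigma\ge\sigma_0e^{-2KT}$, $K\tau\le1/2$ and $D>\kappa\tau$. The right-hand side of \eqref{eq:gap} is then at least
\[
\sigma D^\gamma-\tau\sigma D^{\gamma-1}\Big(KD+\frac{\gamma\kappa}2\Big)\ge\sigma(1-K\tau)\big(D^\gamma-\gamma\kappa\tau D^{\gamma-1}\big)\ge\sigma(1-K\tau)(D-\kappa\tau)^\gamma,
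\]
the last step by concavity. So a full step of the scheme turns $\mathbf P(\rho,\sigma)$ into $\mathbf P(\rho-2\kappa\tau,(1-K\tau)\sigma)$.

By \eqref{eq:trotter}, the exact evolution during a time $t$ turns $\mathbf P(\rho,\sigma)$ into $\mathbf P(\rho-2\kappa t,\sigma e^{-Kt})$. The functions $v_i$ do not change when the signals jump. Hence $\mathbf P(r/2,\sigma_0e^{-KT})$ holds up to time $T$, and we may take $r'=\min\{r/4,\,\sigma_0e^{-KT}(r/4)^\gamma\}$.
\end{proof}

\begin{lem}\label{lem:barrier}
Let $Z$ be admissible, $|v|\le M$ and $s\le t\le T$. If $v\le p$ and $p$ is $P$-Lipschitz, then
\[
V_{s,t}[Z]v\le p+C(P+P^{2\lambda})(t-s).
\]
The symmetric lower bound holds as well. In particular, if $v\in\cB$, then $V_{s,t}[Z]v$ tends to $v(\infty)$ at infinity, uniformly in $s$, $t$ and admissible $Z$.
\end{lem}

\begin{proof}
Before each half step of \eqref{eq:trotter}, replace the current upper bound by its minimum with $M$. By finite speed of propagation, $H(\tau)$ raises a $P$-Lipschitz upper bound by at most $CP\tau$. The map $E_\tau$ raises it by at most
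\[
C\tau\int\min(P|h|,1)\,|h|^{-d-2\lambda}\,dh\le C\tau P^{2\lambda}.
\]
For the last assertion, use barriers with small $P$ which are close to $v(\infty)$ outside a large ball.
\end{proof}

\subsection{The extremal solutions}\label{sec:extremal}

Fix a signal $Z$. In this subsection $Z'$ denotes a step signal near $Z$.

\begin{lem}\label{lem:two}
Let $v\in\cB$. Then $V^+_{s,t}v\in\cU$, and the following hold.
\begin{itemize}
\item[(a)] If $v\prec q\in\cC$, there is $p\in\cC$ such that $V^+_{s,t}v\prec p$, and $p\le V_{s,t}[Z']q$ a.e. for all $Z'$ near $Z$.
\item[(b)] If $V^+_{s,t}v\prec p\in\cC$, then $p\in\cM_{s,t}(v)$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), choose $\delta>0$ with $v\prec q-2\delta$. By uniform continuity, $q-2\delta\ll_rq-\delta\ll_rq$ for some $r>0$. Fix a step signal $Z^0$ close enough to $Z$, and let $v^0=V_{s,t}[Z^0](q-\delta)$. By Proposition~\ref{prop:comp},
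\[
V_{s,t}[Z'](q-2\delta)\ll_{r'}v^0\ll_{r'}V_{s,t}[Z']q\qquad\text{for all $Z'$ near $Z$.}
\]
Let $p$ be a mollification of $v^0$ at a scale smaller than $r'$. By Lemma~\ref{lem:barrier}, $p\in\cC$ and $p(\infty)=q(\infty)-\delta$. Moreover
\[
V_{s,t}[Z'](q-2\delta)+r'\le p\le V_{s,t}[Z']q .
\]
Hence $p-r'\in\cM_{s,t}(v)$, which proves (a).

The function $V^+_{s,t}v$ is bounded, and it is upper semicontinuous as an infimum of continuous functions. In (a) we can take $q(\infty)$ arbitrarily close to $v(\infty)$. Together with the uniform lower bound of Lemma~\ref{lem:barrier}, this shows that $V^+_{s,t}v$ tends to $v(\infty)$ at infinity, and that $v(\infty)$ is the infimum of $p(\infty)$ over $\cM_{s,t}(v)$. So $V^+_{s,t}v\in\cU$, and $V^+_{s,t}v=\inf\cM_{s,t}(v)$ on the compact space $\R^d\cup\{\infty\}$.

Finally, $\cM_{s,t}(v)$ is stable under finite minima. If $V^+_{s,t}v\prec p$, compactness gives an element of $\cM_{s,t}(v)$ below $p$. This proves (b).
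\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
(i) Monotonicity is clear, and $V^+_{s,s}v$ is the upper semicontinuous envelope of $v$. For the flow property we show that
\[
\cM_{s,t'}(v)=\cM_{t,t'}(V^+_{s,t}v).
\]
Let $\bar p$ belong to the right-hand side, so that $V_{t,t'}[Z']p\le\bar p$ for some $p\succ V^+_{s,t}v$. By (b) there is $q\succ v$ with $V_{s,t}[Z']q\le p$. Hence $V_{s,t'}[Z']q\le\bar p$. Conversely, let $V_{s,t'}[Z']q\le\bar p$ with $q\succ v$. The function $p$ given by (a) satisfies $p\succ V^+_{s,t}v$ and $V_{t,t'}[Z']p\le\bar p$.

(ii) The first and third assertions follow from the definition, since $V_{s,t}[Z']$ preserves the order. For the second, the function $p$ given by (a) belongs to the family whose supremum is $V^-_{s,t}\tilde v$.

(iii) By (b) there are $\delta>0$ and $\bar q\succ v$ such that $V_{0,t}[Z']\bar q\le p-\delta$ for all $Z'$ in an open neighbourhood $\mathcal N$ of $Z$. Take $q\in\cC$ with $v\prec q\prec\bar q$, and let $s=\min(t,\tilde t)$. Proposition~\ref{prop:comp} gives $V_{0,s}[Z']q\ll_{r'}V_{0,s}[Z']\bar q$, with $r'$ independent of $s$ and of $Z'$ near $Z$.

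Take the essential supremum of $V_{0,s}[Z']q$ over balls of radius $r'/2$, and mollify it at the scale $r'/2$. This gives a $C/r'$-Lipschitz function $p_1$ with
\[
V_{0,s}[Z']q\le p_1\le V_{0,s}[Z']\bar q-r'.
\]
By Lemma~\ref{lem:barrier}, if $|\tilde t-t|$ is small then $V_{0,\tilde t}[Z']q\le V_{0,t}[Z']\bar q\le p-\delta$. After shrinking $\mathcal N$, we conclude that $V^+_{0,\tilde t}[\tilde Z]\tilde v\le p-\delta$ for all signals $\tilde Z\in\mathcal N$ and all $\tilde v\prec q$. Taking the infimum over $p$ gives \eqref{eq:sandwich}.

(iv) Let $N^\pm(u_0)=\int_0^\infty\!\int e^{-t}\,V^\pm_{0,t}u_0\,\w\,dx\,dt$. By (ii), the open intervals $(N^-(u_0+\theta),N^+(u_0+\theta))$ are pairwise disjoint. So only countably many are non-empty. By \eqref{eq:sandwich} and Fatou's lemma, the nonnegative function $N^+-N^-$ is upper semicontinuous on $\cC$. Its zero set is therefore a $G_\delta$, and we have just seen that it is dense.
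\end{proof}

\section{Proof of Theorem \ref{thm:rds}: The Random Dynamical System}\label{sec:rds}

\subsection{The cocycle property}

If a step signal is composed on the right with a fixed element of $\cD$, the operators $V_{s,t}$ are conjugated by that element. Such a conjugation preserves $\cC$ and the relation $\prec$. So Definition~\ref{def:max} gives
\[
V^+_{s,s+t}[Z]=Z_s^{-1}\circ V^+_{0,t}[Z_{s+\cdot}\circ Z_s^{-1}]\circ Z_s .
\]
Since $Z_{s+\cdot}(\omega)\circ Z_s(\omega)^{-1}=Z(\vartheta_s\omega)$, the cocycle property follows from Theorem~\ref{thm:path}(i).

The sets $\{u\prec p\}$ generate a second countable topology on $\cU$, because $\cC$ is separable. By Theorem~\ref{thm:path}(iii), the map $(t,Z,u)\mapsto U_t^+[Z]u$ is continuous for this topology when $Z$ ranges over continuous signals. Hence $\Psi$ is jointly measurable.

\subsection{Uniqueness for a fixed datum}

Let $t_i=i/n$, and let $Z^n_t=Z_{t_i}$ on $[t_i,t_{i+1})$. Then $Z^n\to Z$. Given $\delta>0$, choose $q_-\prec u_0\prec q_+$ in $\cC$ with $\|q_+-q_-\|_\w\le\delta$. This is possible because $u_0$ is continuous a.e. Put
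\[
u^n_\pm(t)=Z^n_t\big(V_{0,t}[Z^n]q_\pm\big),\qquad D^n(t)=e^{-C_*t}\int\big(u^n_+(t)-u^n_-(t)\big)\w\,dx\ge0 .
\]
By \eqref{eq:wcontr}, $D^n$ does not increase between grid points.

The functions $u^n_\pm(t_{i+1}-)$ are $\mathcal F_{t_i}$-measurable. The map $Z_{t_{i+1}}\circ Z_{t_i}^{-1}$ is independent of $\mathcal F_{t_i}$, and its expectation is the identity. Hence $(D^n(t_i))_i$ is a nonnegative supermartingale, and $\PP(\sup_tD^n(t)>a)\le\delta/a$ for $a>0$.

By Lemma~\ref{lem:two}(a), $U_t^+u_0\le\liminf_nu^n_+(t)$ a.e., for every $t$. Likewise $U_t^-u_0\ge\limsup_nu^n_-(t)$. Applying Fatou's lemma in $x$ and then in $\omega$, we find
\[
\PP\Big(\sup_{t\ge0}e^{-C_*t}\|U^+_tu_0-U^-_tu_0\|_\w>a\Big)\le\frac\delta a .
\]
Since $\delta$ is arbitrary, the two solutions agree. Call their common value $u$.

\subsection{Identification with the entropy solution}

Let $u_0\in L^2(\R^d)$ in addition. Set $v^n(t)=V_{0,t}[Z^n]u_0$, and for $t\in[t_i,t_{i+1})$ let
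\[
u^n(t)=Z_{t_i}(v^n(t)),\qquad\hat u^n(t)=Z_t(v^n(t_{i+1})).
\]
Both processes are adapted, because $v^n(t_{i+1})$ is $\mathcal F_{t_i}$-measurable. Almost surely they are bounded on bounded time intervals, uniformly in $n$. By Theorem~\ref{thm:path}(ii) and \eqref{eq:sandwich}, both converge a.e. to $u$. In particular $u$ has a predictable version. Since $S(t)$ does not increase the $L^2$ norm and $\E|Z_t(\xi)|^2\le e^{Ct}\xi^2$, Fatou's lemma gives $\E\|u(t)\|_{L^2}^2\le e^{Ct}\|u_0\|_{L^2}^2$.

On each interval $(t_i,t_{i+1})$, the function $u^n$ satisfies the deterministic entropy inequalities. Summing over $i$, we obtain the inequality of Definition~\ref{def:entropy} for $u^n$, with its second line replaced by
\[
\sum_i\int\big(\eta(u^n(t_{i+1}))-\eta(u^n(t_{i+1}-))\big)\varphi(t_{i+1})\,dx .
\]
On $[t_i,t_{i+1})$, the process $\hat u^n(\cdot,x)$ solves the scalar equation in \eqref{eq:sde}, and it goes from $u^n(t_{i+1}-,x)$ to $u^n(t_{i+1},x)$. By It\^o's formula, the last sum equals
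\[
\frac12\sum_k\iint\eta''(\hat u^n)g_k(\hat u^n)^2\varphi^n\,dx\,dt+\sum_k\iint\eta'(\hat u^n)g_k(\hat u^n)\varphi^n\,dx\,d\beta_k,
\]
where $\varphi^n=\varphi(t_{i+1})$ on $[t_i,t_{i+1})$.

Let $n\to\infty$. All Lebesgue integrals converge almost surely, by dominated convergence. For the same reason, the quadratic variation of the difference between the stochastic integral and its counterpart for $u$ tends to zero. So the stochastic integral converges in probability. Thus $u$ satisfies Definition~\ref{def:entropy}, and by the uniqueness theorem of \cite{BKV} it is the stochastic entropy solution. \qed

\section{Proof of Theorem \ref{thm:lip}: Lipschitz Flow in One Dimension}\label{sec:lip}

Let $t_i$ and $Z^n$ be as in Section~\ref{sec:rds}. We prove the Lipschitz estimate for the solutions $u=Z^n_t(v)$ and $\tilde u=Z^n_t(\tilde v)$ driven by $Z^n$, with a constant independent of $n$. Replacing the data by their minimum and maximum, we may assume that $u\le\tilde u$.

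Recall the Hopf--Lax formula. If $\psi$ is a primitive of $u(t_i)$ and $\tau=t-t_i\in(0,1/n]$, then a primitive of $u(t-)$ is
\begin{equation}\label{eq:HL}
\min_y\Big\{\psi(y)+\tau f^*\Big(\frac{x-y}\tau\Big)\Big\}.
\end{equation}
The minimizer $y(x)$ is non-decreasing in $x$. It is unique at the points of continuity of $u(t-)$, that is, outside a countable set, and there $x-y(x)=\tau f'(u(t-,x))$.

\step{1}{Regularity at positive times} Let $a_t(\theta)=\int_0^tf'(Z^n_s(\theta))\,ds$. We claim that $x-a_t(v(t,x))$ is non-decreasing in $x$. For $t\le t_1$ this function is $y(x)$.

Suppose that the claim holds at $t_i$, with $i\ge1$. Then $u(t_i)$ has one-sided limits and no upward jump. Minimality in \eqref{eq:HL} gives
\[
u(t_i,y(x)-)\le u(t-,x)\le u(t_i,y(x)+).
\]
So $y(x)$ is a point of continuity of $u(t_i)$, and
\begin{equation}\label{eq:char}
v(t,x)=v(t_i,y(x)),\qquad x-a_t(v(t,x))=y(x)-a_{t_i}\big(v(t_i,y(x))\big).
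\end{equation}
This proves the claim.

Since $|a_s|\le Cs$, the claim shows that $a_s(v(s,\cdot))$ has total variation $O(s)$ on intervals of length $O(s)$. By \eqref{eq:convex}, $|a_s(\theta)-a_s(\theta')|\ge cs|\theta-\theta'|^m$. Hence
\begin{equation}\label{eq:var}
\sum_j|v(s,y_{j+1})-v(s,y_j)|^m\le C
\end{equation}
for every monotone sequence $(y_j)$ in an interval of length $O(s)$. The same holds for $\tilde v$.

\step{2}{Transport of the difference} Let $w=\tilde u-u\ge0$ and $G(t,x)=\int_{-\infty}^xw(t)$. Let $y(x)$ and $\tilde y(x)$ be the minimizers for $u$ and $\tilde u$ at time $t_{i+1}$. Using each of them as a competitor in the other minimization problem, we get
\begin{equation}\label{eq:quant}
G(t_i,\tilde y(x))\le G(t_{i+1}-,x)\le G(t_i,y(x)).
\end{equation}
The measures $w(t_i)\,dx$ and $w(t_{i+1}-)\,dx$ have the same mass. Let $x_i\mapsto x_{i+1}$ be the monotone map which carries the first to the second. It is defined by $G(t_i,x_i)=G(t_{i+1}-,x_{i+1})$. By \eqref{eq:quant}, for $w(t_i)\,dx$-almost every $x_i$,
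\begin{equation}\label{eq:between}
\tilde y(x_{i+1})\le x_i\le y(x_{i+1}).
\end{equation}

For $\xi=(\theta,\tilde\theta)$ set $J_t(\xi)=\log Z_t[\theta,\tilde\theta]$. At time $t_i$ the density $w$ is multiplied by $\exp\big((J_{t_i}-J_{t_{i-1}})(v,\tilde v)\big)$. Therefore, for $s=t_j>0$ and $j<N\le2j$,
\begin{equation}\label{eq:mass}
\int w(t_N)\,dx=\int\exp\Big(\sum_{i=j+1}^N(J_{t_i}-J_{t_{i-1}})(\xi_i)\Big)\,w(s,x_j)\,dx_j,\qquad\xi_i=(v,\tilde v)(t_i,x_i).
\end{equation}

\step{3}{Young's estimate} For almost every trajectory, all the $x_i$ are points of continuity. Iterating \eqref{eq:char} back to time $s$ gives $v(t_i,x_i)=v(s,y_i)$ and $\tilde v(t_i,x_i)=\tilde v(s,\tilde y_i)$ for some points $y_i,\tilde y_i$. By \eqref{eq:between} and the monotonicity of minimizers, $y_i$ is non-decreasing in $i$ and $\tilde y_i$ is non-increasing. Both stay within distance $Cs$ of $x_j$. By \eqref{eq:var}, the $m$-variation of $(\xi_i)_{j\le i\le N}$ is at most $C$.

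Next, $\|J_t-J_{t'}\|_{C^1([-M,M]^2)}\le C|t-t'|^\alpha$. Hence $\Xi_{ab}=(J_{t_b}-J_{t_a})(\xi_b)$ satisfies, for $a<b<c$,
\[
|\Xi_{ab}|\le C(t_b-t_a)^\alpha,\qquad|\Xi_{ac}-\Xi_{ab}-\Xi_{bc}|\le C(t_c-t_a)^\alpha|\xi_c-\xi_b| .
\]
We now use Young's argument \cite{Yo}. In a partition of $[s,t_N]$ by grid points with $l\ge1$ interior points, one point can be removed at a cost of at most $C(s/l)^\alpha l^{-1/m}$. These costs are summable in $l$, because $\alpha+1/m>1$. So the sum in \eqref{eq:mass} is at most $Cs^\alpha$.

Apply this with $s=2^l/n$, $l\ge0$, and note that the first jump changes the mass by a bounded factor. We obtain
\[
\|w(t)\|_{L^1}\le C\exp\Big(C\sum_{2^l/n\le T}(2^l/n)^\alpha\Big)\|w(0)\|_{L^1}\le C\|w(0)\|_{L^1},\qquad t\le T .
\]

\step{4}{Passing to the limit} By finite speed of propagation the estimate localizes: the integral of $w(t)$ over $[-R,R]$ is controlled by that of $w(0)$ over $[-R-CT,R+CT]$. Apply it to data $q_-\prec u_0\prec q_+$ which are close in $L^1_{\rm loc}$. As in Section~\ref{sec:rds}, Lemma~\ref{lem:two}(a) gives $U_t^+u_0=U_t^-u_0$ a.e. The approximate solutions then converge by \eqref{eq:sandwich}, and the Lipschitz estimate passes to the limit.

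If $m<2$, the Brownian signal satisfies the hypothesis on an invariant set of full measure. The cocycle of Theorem~\ref{thm:rds} extends by continuity from $C_c(\R)$ to $L^1\cap L^\infty$. By \eqref{eq:mean}, the extension is a modification of the solution map. \qed

\section{Proof of Theorem \ref{thm:noflow} and Corollary \ref{cor}: Non-Existence of a Continuous Flow}\label{sec:noflow}

\subsection{Oscillations of the signal}

Set
\[
L_t=Z_t(\xi),\qquad\Gamma_t(\theta)=\frac{Z_t(\theta)}{L_t},\qquad Y_t=\Gamma_t'(0).
\]
Note that $\Gamma_t(0)=0$. By It\^o's formula, $\log Y$ has a bounded drift, and its quadratic variation has the density
\[
\sum_k\big(g_k'(0)-g_k(L_t)/L_t\big)^2 .
\]
This density is continuous, bounded, and positive at $t=0$. This is where the nonlinearity of the noise is used. Let $T_*$ be the minimum of $1$, the exit time of $L$ from $(\xi/2,(\xi+\bar u)/2)$, and the first time at which the density falls to half its initial value.

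Since $m>2$, we can fix $\mu\in(0,1/20)$ with $m(\frac12-4\mu)>1$. Let $\alpha=\frac12-\mu$. To a small number $\delta>0$ we associate
\[
\eps=\delta^{\frac12-4\mu},\qquad h=\delta^{\frac12-2\mu},\qquad\ell=\delta^{1-5\mu}.
\]
As $\delta\to0$,
\begin{equation}\label{eq:scales}
\eps^m=o(\delta),\qquad\delta^\alpha+\eps\ell^\alpha=o(h),\qquad\eps h=\ell\,\delta^{-\mu}.
\end{equation}

\begin{lem}\label{lem:rough}
Almost surely, for all sufficiently small $\delta$, every interval of length $\ell$ in $[0,T_*]$ contains times $s_1<s_2$ with $Y_{s_1}-Y_{s_2}\ge h$.
\end{lem}

\begin{proof}
We have $h=\ell^\nu$ for some $\nu\in(1/2,1)$. Split an interval of length $\ell$ into $N=\lfloor\ell^{1/2-\nu}\rfloor$ equal parts. The probability that a Brownian motion decreases by $\sqrt{\ell/N}$ on none of them is at most $e^{-cN}$. Moreover $\ell^\nu=o(\sqrt{\ell/N})$. The Borel--Cantelli lemma, applied to dyadic intervals, gives the statement for Brownian motion, with any fixed multiple of $h$ in place of $h$. On $[0,T_*]$, $\log Y$ is a Brownian motion under a bi-Lipschitz time change, plus a Lipschitz function. The lemma follows.
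\end{proof}

From now on we fix a path for which Lemma~\ref{lem:rough} holds and $Z$ is $\alpha$-H\"older. Constants may depend on this path. We also fix $t\in(0,T_*)$ and set $t_0=t/2$.

\subsection{Separation of two shocks}

We construct plane waves in the direction $e$, in the frame moving with velocity $f'(0)$. They will satisfy $0\le v\le\xi$, so that $A(u)=0$ and the equation is one-dimensional, with flux $F$. Away from shocks, $v$ is constant along the characteristics $x+a_s(v)$, where
\[
a_s(\theta)=\int_0^sF'(Z_r(\theta))\,dr .
\]

A \emph{bump of scale $\delta$} is a trapezoid of height $\eps$ whose two ramps have length $\delta$. By \eqref{eq:flat}, we have $0\le a_s\le C\eps^m$ and $|a_s'|\le C\eps^{m-1}$ on $[0,\eps]$. So, for small $\delta$, \eqref{eq:scales} shows that the characteristics issued from a bump do not cross before $T_*$. Its support does not move, its plateau moves to the right by less than $\delta$, and its slope stays below $2\eps/\delta$ in absolute value.

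Let $b_0$ be a finite sum of small bumps with disjoint supports in $[0,\infty)$, and let $b(s,x)$ be its evolution along characteristics. A shock with left state $\xi$ and right state $b$ is admissible, since $F$ is convex. It moves according to
\begin{equation}\label{eq:ode}
\dot X(s)=\sigma\big(s,b(s,X(s))\big),\qquad\sigma(s,\theta)=F[L_s,Z_s(\theta)]\in[c,C].
\end{equation}

\begin{lem}\label{lem:sep}
There is $\delta_*>0$ with the following property. For every $\delta_0\in(0,\delta_*)$ one can choose $b_0$ so that the solutions of \eqref{eq:ode} with $X_1(t_0)=-\delta_0$ and $X_2(t_0)=0$ have both passed the support of $b_0$ at time $t$, and $X_2(t)-X_1(t)\ge\delta_*$.
\end{lem}

\begin{proof}
We add the bumps one at a time. Suppose that at some time $s_0\ge t_0$ both shocks have passed all the bumps chosen so far, and that their distance is $\delta<\delta_*$. The distance stays constant as long as both shocks see the same value of $b$.

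\step{1}{Placing a bump} Take $s_1<s_2$ in $[s_0,s_0+\ell]$ as in Lemma~\ref{lem:rough}. Since $Y$ is $\alpha$-H\"older and $\delta^\alpha=o(h)$, we have $\delta=o(s_2-s_1)$.

Let the new bump begin at $X_2(s_1)$. Compute $X_2(s_2)$ as if its plateau were infinite, and then let the plateau of $b_0$ end at this point. The plateau moves to the right, so the cut has no effect on the shocks before time $s_2$. For a suitable constant $C_1$, both shocks are on the plateau during $[s_1+C_1\delta,s_2]$. At time $s_2+C_1\delta\le s_0+2\ell$ both have left the bump.

\step{2}{Crossing a ramp} Let $r$ be $s_1$ or $s_2$. For $s\in[r,r+C_1\delta]$ consider
\[
N_r(s)=\int_{X_1(s)}^{X_2(s)}\big(1-\Gamma_r(b(s,x))\big)\,dx .
\]
Using \eqref{eq:ode} and $\partial_sb=-F'(Z_s(b))\,\partial_xb$, we find $\dot N_r=\int_{X_1}^{X_2}Q_{r,s}(b)\,\partial_xb\,dx$, where
\[
Q_{r,s}(\theta)=\partial_\theta\big[(1-\Gamma_r(\theta))\,\sigma(s,\theta)\big]+\Gamma_r'(\theta)F'(Z_s(\theta)).
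\]
Now
\[
(1-\Gamma_s(\theta))\,\sigma(s,\theta)=\frac{F(L_s)-F(Z_s(\theta))}{L_s},
\]
and therefore $Q_{s,s}=0$. It follows that $|Q_{r,s}|\le C\|\Gamma_r-\Gamma_s\|_{C^1([0,\eps])}\le C\delta^\alpha$ on $[0,\eps]$. Hence $|\dot N_r|\le C\eps\delta^{\alpha-1}N_r$, and
\begin{equation}\label{eq:ramp}
N_r(r+C_1\delta)=\big(1+O(\eps\delta^\alpha)\big)N_r(r).
\end{equation}

\step{3}{The gain} Let $\delta'$ be the distance between the shocks on the plateau, and $\delta''$ their distance after the bump. Up to factors $1+O(\eps\delta^\alpha)$, \eqref{eq:ramp} says that
\[
(1-\Gamma_{s_1}(\eps))\,\delta'=\delta,\qquad\delta''=(1-\Gamma_{s_2}(\eps))\,\delta' .
\]
By Taylor's formula,
\[
\Gamma_{s_1}(\eps)-\Gamma_{s_2}(\eps)=\eps(Y_{s_1}-Y_{s_2})+O(\eps^2\ell^\alpha)\ge\eps h-C\eps^2\ell^\alpha .
\]
If $\delta_*$ is small, \eqref{eq:scales} gives
\[
1+\tfrac12\ell\,\delta^{-\mu}\le\delta''/\delta\le2 .
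\]
So $\delta^\mu$ increases by at least $c\ell$ in a time at most $2\ell$. After finitely many bumps the distance exceeds $\delta_*$. The total time used is at most $C\delta_*^\mu$, whatever the value of $\delta_0$. It remains to choose $\delta_*$ so that $C\delta_*^\mu<t-t_0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:noflow}]
Let $\phi$ be the continuous non-increasing function which equals $0$ on $[0,\infty)$, equals $\theta$ at the point $-a_{t_0}(\theta)$ for $\theta\in[0,\xi]$, and equals $\xi$ further to the left. Its characteristics focus at time $t_0$ into a single shock at the origin. So the data $\phi(\cdot+\delta_0)+b_0$ and $\phi+b_0$ produce the shocks $X_1$ and $X_2$ of Lemma~\ref{lem:sep}.

Now replace $Z$ by a nearby step signal. Keep $b_0$, and define $\phi$ from the new signal. The same formulas give exact entropy solutions. As the step signal tends to $Z$, the new $\phi$ converges uniformly to the old one. The shock positions converge too, since the right-hand side of \eqref{eq:ode} is Lipschitz in $X$ for fixed $b_0$.

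Let $\delta_0\to0$. The functions $b_0$ are supported in a fixed interval and are uniformly H\"older with exponent $\frac12-4\mu$. Along a subsequence they converge uniformly, and the positions $X_i(t)$ converge to limits $x_i$ with $x_2-x_1\ge\delta_*$. We view the data as functions of $e\cdot x$, and multiply them by a fixed cut-off which equals $1$ on $B_{R-2}$ and vanishes outside $B_{R-1}$. If $R$ is large in terms of $\|f'\|_\infty$, this does not change the solutions in $B_{R/2}$ up to time $1$, and the open set
\[
\Sigma=\big\{x\in B_{R/2}:\ x_1<e\cdot(x-tf'(0))<x_2\big\}
\]
is not empty.

A diagonal choice gives step signals $Z^j\to Z$ and two sequences of data $u^j_1,u^j_2$, which converge uniformly to the \emph{same} continuous function $u_0$, such that
\begin{equation}\label{eq:split}
V_{0,t}[Z^j]u^j_1\to0,\qquad V_{0,t}[Z^j]u^j_2\to\xi\qquad\text{a.e. in }\Sigma .
\end{equation}
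By \eqref{eq:sandwich}, $U^-_tu_0\le0$ and $U^+_tu_0\ge L_t$ a.e. in $\Sigma$. This proves (i).

For (ii), fix a countable dense subset $\mathcal Q$ of $C_0(B_R)$. By Theorem~\ref{thm:rds}, almost surely $\tilde U_tq=U^+_tq=U^-_tq$ a.e., for all $q\in\mathcal Q$ and all rational $t$. There are $q_\pm\in\mathcal Q$, arbitrarily close to $u_0$, with $q_-<u_0<q_+$ on $\overline B_{R-1}$.

For large $j$ we have $q_-\le u^j_1$ and $u^j_2\le q_+$ on this ball. The solutions issued from $q_\pm$ stay in $[-\bar u,\bar u]$ up to time $t$, so the local comparison principle applies to them. Then \eqref{eq:split} and \eqref{eq:sandwich} give $\tilde U_tq_-\le0$ and $\tilde U_tq_+\ge L_t$ a.e. in $\Sigma$. So $\tilde U_t$ is discontinuous at $u_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If an analytic $g_k$ is not linear, then $g_k(\xi)\ne g_k'(0)\xi$ for all small $\xi>0$.

(i) Since $d\ge3$, there is a unit vector $e$ orthogonal to $f''(0)$ and $f'''(0)$. Then $F''(u)=au^j(1+o(1))$ with $j\ge2$ and $a\ne0$. Replacing $e$ by $-e$ if necessary, we may assume $a>0$. So \eqref{eq:flat} holds with $m=3$ and a small $\bar u$. By Theorem~\ref{thm:noflow}, there is no continuous flow unless all the $g_k$ are linear.

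If they are linear, then $Z_t(\theta)=Z_t(1)\theta$. The operators $V_{s,t}[Z^n]$ are then $L^1$ contractions and satisfy \eqref{eq:wcontr}. The flow is obtained as in Step~4 of Section~\ref{sec:lip}, with \eqref{eq:wcontr} in place of the localized estimate.

(ii) If $q<3$, apply Theorem~\ref{thm:lip} with $m=\max(1,q-1)$. If $q>3$, apply Theorem~\ref{thm:noflow} with $m=q-1$.
\end{proof}

\section{Extension to Space-Dependent Noise}\label{sec:ext}

Let $A=0$, let $f$ be in addition $C^2$, and let $g_k=g_k(x,u)$. We assume that all the $g_k$ are supported in a fixed compact subset of $\R^d\times\R$, that $g_k(x,0)=0$, and that $\sum_k\|g_k\|^2_{C^4}<\infty$.

The set $\cD$ now consists of the $C^2$ functions $z(x,\xi)$ with $\partial_\xi z>0$ and $z(x,\xi)=\xi$ outside a fixed compact set. Compositions and inverses act on the variable $\xi$, and all norms include the derivatives in $x$. The solution $Z_t(x,\xi)$ of \eqref{eq:sde} is again a continuous signal and a cocycle, as one sees by adding the equation $dx=0$.

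\begin{thm}
Theorems~\ref{thm:path} and~\ref{thm:rds} remain valid in this setting.
\end{thm}

\begin{proof}
For large $M$, the constants $\pm M$ are fixed by every $V_{s,t}$. The estimate of Lemma~\ref{lem:barrier} holds with $1+P$ in place of $P+P^{2\lambda}$. Its last assertion follows from finite speed of propagation. Uniqueness of the entropy solution is proved in \cite[Section 7]{BKV}. So the arguments of Sections~\ref{sec:extremal} and~\ref{sec:rds} apply once we have Proposition~\ref{prop:comp}.

Suppose that $v_1\ll_\rho v_2$ with $\eps\le\rho\le1$, and that $Z^i\equiv z_i$ during a short time $\tau$. Set
\[
\Theta_{x,y,\nu}(u)=z_2\big(x,\,z_1^{-1}(x+y,u)+\nu\big).
\]
Our assumption reads $\Theta_{x,y,\rho}(u_1(x+y))\le u_2(x)$ for $|y|<\rho$. For $|y|\le\rho$ and $0\le\nu\le\rho$, the chain rule gives
\begin{equation}\label{eq:theta}
|\Theta-\id|+|\nabla_x\Theta|\le C\rho,\qquad|\nabla_y\Theta|\le C,\qquad\partial_\nu\Theta\ge1/\Lambda .
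\end{equation}
In particular, \eqref{eq:speeds} holds with $\kappa=C\rho$.

Fix $x_0\in\R^d$ and $|y_0|<\rho-2\kappa\tau$. By \eqref{eq:theta}, for a suitable $C_2$ the frozen map $\Theta=\Theta_{x_0,y_0,(1-C_2\tau)\rho}$ satisfies
\[
\Theta_{x,y,(1-2C_2\tau)\rho}\le\Theta\le\Theta_{x,y,\rho}\qquad\text{for }|x-x_0|\le(1+\|f'\|_\infty)\tau,\quad|y-y_0|\le2\kappa\tau .
\]
Apply the local form of Lemma~\ref{lem:shock} to $u_1(\cdot+y_0)$, $u_2$ and $\Theta$, with $r=2\kappa\tau$. After time $\tau$ we get
\[
v_1(\cdot+y_0)+(1-2C_2\tau)\rho\le v_2\qquad\text{a.e. in }B(x_0,\tau).
\]
Since $x_0$ and $y_0$ are arbitrary, $v_1\ll_{(1-C\tau)\rho}v_2$. By iteration, Proposition~\ref{prop:comp} holds with $\eps=r'=re^{-2CT}$.
\end{proof}

\appendix

\section{The Auxiliary Scheme}\label{app}

We prove \eqref{eq:trotter}. The kernel of $\LL^\tau$ has mass $C\tau^{-2\lambda}$. So $E_\tau$ preserves the order as soon as $C\|A'\|_\infty\tau^{1-2\lambda}\le1$. It commutes with translations and conserves the integral. Hence it is an $L^1$ contraction and does not increase the $BV$ norm. Monotonicity and \eqref{eq:weight} show that $E_\tau H(\tau)$ is $(1+C\tau)$-Lipschitz for $\|\cdot\|_\w$. In view of \eqref{eq:wcontr}, it is therefore enough to consider data in $L^1\cap L^\infty\cap BV$.

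Since $\lambda<1/2$, we have
\begin{equation}\label{eq:bv}
\|\LL_r[\varphi]\|_{L^1}\le Cr^{1-2\lambda}\|\varphi\|_{BV},\qquad\|\LL^r[\varphi]\|_{L^1}\le C\|\varphi\|_{BV}.
\end{equation}
Let $u^\tau$ evolve by $H$ between the multiples of $\tau$, and jump by $E_\tau$ at these times. It is bounded in $L^\infty\cap BV$. By \eqref{eq:bv}, $\|u^\tau(t)-u^\tau(s)\|_{L^1}\le C(|t-s|+\tau)$. So a subsequence converges in $L^1_{\rm loc}$, locally uniformly in time, to a function $u$. By \eqref{eq:bv} again, $\LL^\tau[A(u^\tau)]\to\LL[A(u)]$ in the same sense.

For convex $\eta\in C^2$, the jumps satisfy
\[
\eta(E_\tau u^\tau)-\eta(u^\tau)\le-\tau\,\eta'(E_\tau u^\tau)\,\LL^\tau[A(u^\tau)].
\]
Adding Kru\v{z}kov's inequalities between the jumps and passing to the limit, we get
\[
\partial_t\eta(u)+\Div\zeta(u)+\eta'(u)\LL[A(u)]\le0 .
\]
Finally, $\eta'(a)(A(a)-A(b))\ge A^\eta(a)-A^\eta(b)$, so that $\eta'(u)\LL_r[A(u)]\ge\LL_r[A^\eta(u)]$. Thus $u$ is an entropy solution. By uniqueness \cite{CJ} it is the one given by $S$, and the whole sequence converges.

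\begin{thebibliography}{99}

\bibitem{Al} N. Alibaud, Entropy formulation for fractal conservation laws, \emph{J. Evol. Equ.} 7 (2007).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{AS} L. Arnold and M. Scheutzow, Perfect cocycles through stochastic differential equations, \emph{Probab. Theory Related Fields} 101 (1995).

\bibitem{BSS} G. Barles, H. M. Soner and P. E. Souganidis, Front propagation and phase field theory, \emph{SIAM J. Control Optim.} 31 (1993).

\bibitem{BVW} C. Bauzet, G. Vallet and P. Wittbold, The Cauchy problem for conservation laws with a multiplicative stochastic perturbation, \emph{J. Hyperbolic Differ. Equ.} 9 (2012).

\bibitem{BKV} N. Bhauryal, U. Koley and G. Vallet, A fractional degenerate parabolic-hyperbolic Cauchy problem with noise, \emph{J. Differential Equations} 284 (2021).

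\bibitem{Ch} A. Chaudhary, Stochastic degenerate fractional conservation laws, arXiv:2109.11889.

\bibitem{CJ} S. Cifani and E. R. Jakobsen, Entropy solution theory for fractional degenerate convection-diffusion equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

\bibitem{DV} A. Debussche and J. Vovelle, Scalar conservation laws with stochastic forcing, \emph{J. Funct. Anal.} 259 (2010).

\bibitem{EKMS} W. E, K. Khanin, A. Mazel and Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, \emph{Ann. of Math.} 151 (2000).

\bibitem{EJ} J. Endal and E. R. Jakobsen, $L^1$ contraction for bounded (nonintegrable) solutions of degenerate parabolic equations, \emph{SIAM J. Math. Anal.} 46 (2014).

\bibitem{ES} L. C. Evans and J. Spruck, Motion of level sets by mean curvature. I, \emph{J. Differential Geom.} 33 (1991).

\bibitem{FeG} B. Fehrman and B. Gess, Path-by-path well-posedness of nonlinear diffusion equations with multiplicative noise, \emph{J. Math. Pures Appl.} 148 (2021).

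\bibitem{FN} J. Feng and D. Nualart, Stochastic scalar conservation laws, \emph{J. Funct. Anal.} 255 (2008).

\bibitem{Fl} F. Flandoli, \emph{Regularity Theory and Stochastic Flows for Parabolic SPDEs}, Gordon and Breach, 1995.

\bibitem{FG} P. K. Friz and B. Gess, Stochastic scalar conservation laws driven by rough paths, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016).

\bibitem{FV} P. K. Friz and N. B. Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press, 2010.

\bibitem{Gi} Y. Giga, Viscosity solutions with shocks, \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{Ho} M. Hofmanov\'a, Scalar conservation laws with rough flux and stochastic forcing, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 4 (2016).

\bibitem{HR} H. Holden and N. H. Risebro, Conservation laws with a random source, \emph{Appl. Math. Optim.} 36 (1997).

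\bibitem{KS} K. H. Karlsen and E. B. Storr{\o}sten, Analysis of a splitting method for stochastic balance laws, \emph{IMA J. Numer. Anal.} 38 (2018).

\bibitem{Kr} S. N. Kru\v{z}kov, First order quasilinear equations with several independent variables, \emph{Mat. Sb.} 81 (1970).

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{LPS} P.-L. Lions, B. Perthame and P. E. Souganidis, Scalar conservation laws with rough (stochastic) fluxes, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

\bibitem{LS} P.-L. Lions and P. E. Souganidis, Fully nonlinear stochastic pde with semilinear stochastic dependence, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 331 (2000).

\bibitem{LY} T.-P. Liu and T. Yang, A new entropy functional for a scalar conservation law, \emph{Comm. Pure Appl. Math.} 52 (1999).

\bibitem{Si} L. Silvestre, Oscillation properties of scalar conservation laws, \emph{Comm. Pure Appl. Math.} 72 (2019).

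\bibitem{Yo} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936).

\end{thebibliography}

\end{document}
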